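# RIGIDITY OF WREATH PRODUCT II₁ FACTORS WITH HYPERFINITE BASE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be the hyperfinite II₁ factor and let $R\wr G=(\overline{\bigotimes}_G R)\rtimes G$ be the crossed product by the Bernoulli shift of a countable group $G$. We prove that if $G$ is non-amenable, then every isomorphism of $R\wr G$ onto an amplification of $R\wr H$ identifies the two infinite tensor products, up to unitary conjugacy. In particular, $G\simeq H$. No other assumption is made on the groups. As a consequence, every non-amenable countable group $G$ is determined by the group factor $L(S_\infty\wr G)$. The proof rests on a local rigidity theorem for automorphisms of wreath products with an arbitrary II₁ factor as base.

## 0. Introduction.

A basic problem in the theory of II₁ factors is to decide how much of a group can be read off from a factor built out of it. Bernoulli shifts have been a main testing ground for this problem since Popa applied deformation/rigidity theory to them ([Po1,2,3]).

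Given a tracial von Neumann algebra $N$ and a countable group $G$, let $G$ act on $\overline{\bigotimes}_G N$ by translating the tensor factors. The crossed product is the *wreath product* $N\wr G$. We call $N$ its *base* and $\overline{\bigotimes}_G N$ its *core*. When $N$ is a II₁ factor, $G$ is the quotient of the normalizer of the core by the unitary group of the core. To recover the group, it is thus enough to recover the core.

Ioana did this for ICC groups in two situations: when the bases are weakly rigid, and when the bases are non-hyperfinite and the groups are amenable ([Io]). Isono and Marrakchi recovered arbitrary groups, up to finite normal subgroups, when the bases are diffuse full factors ([IM]). In all these results the rigidity is supplied by the base, and the hyperfinite II₁ factor $R$ is excluded.

For the base $R$ some hypothesis on the group is needed, since $R\wr G\simeq R$ for every amenable $G$ ([Co]). Popa and Vaes located the core for large classes of weakly amenable groups, including the ICC hyperbolic groups ([PV1,2]). We show that non-amenability alone is enough.

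**Theorem 0.1.** *Let $G$ be a non-amenable countable group and let $H$ be any countable group. If $\theta:R\wr G\to(R\wr H)^t$ is an isomorphism for some $t>0$, then there is a unitary $u\in(R\wr H)^t$ such that*
$$\theta\Big(\overline{\bigotimes}_G R\Big)=u\Big(\overline{\bigotimes}_H R\Big)^t u^*.$$
*In particular, $G\simeq H$. If $t=1$, then $\mathrm{Ad}(u^*)\circ\theta$ comes from a cocycle conjugacy of the two Bernoulli shifts.*

This classifies a natural family of group factors.

**Corollary 0.2.** *Let $K,K'$ be countably infinite amenable ICC groups, for instance $S_\infty$, and let $G,H$ be countable groups. Then $L(K\wr G)\simeq L(K'\wr H)$ if and only if $G\simeq H$ or both $G$ and $H$ are amenable.*

Thus $G\mapsto L(S_\infty\wr G)$ is one-to-one on the isomorphism classes of all non-amenable countable groups. For an abelian base, Popa proved a statement of this kind within a class of weakly rigid groups, as a relative version of Connes' rigidity conjecture ([Po2]). Very recently, Zhao proved that classical Bernoulli crossed products of non-amenable groups have a unique Cartan subalgebra ([Zh]). That theorem recovers the orbit equivalence relation, which in general does not determine the group ([Bo]).

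Our proof uses neither the results of [Zh] nor any approximation property of $G$. It starts from the following statement, which holds for every II₁ base.

**Theorem 0.3.** *Let $N$ be a II₁ factor, let $G$ be a non-amenable countable group and let $A$ be the core of $M=N\wr G$. For every $\varepsilon>0$, each automorphism $\beta$ of $M$ close enough to the identity satisfies $\beta(A)=wAw^*$ for some unitary $w\in M$ with $\|w-1\|_2\le\varepsilon$.*

Closeness here refers to pointwise convergence. The hypothesis therefore concerns finitely many elements of $M$, while the conclusion is uniform on $A$.

To prove it, we fix a symmetry $z\in N$ of trace zero and consider its copies $z_i$, $i\in G$. On $L^2(M)$, the left multiplications by the $z_i$ and the right multiplications by the $\beta(z_i)$ define two random sign configurations on $G$. Spectral gap forces them to agree on a subset of $G$ so thick that any two such subsets through the identity have a large intersection. An independent configuration cannot agree with one of its own translates on such an intersection, and this locates $\beta(A)$.

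Theorem 0.1 follows by applying Theorem 0.3, for one wreath product decomposition, to automorphisms coming from the other. Since $R$ is an infinite tensor product, there are so many of these near the identity that they sweep out a large part of the second core.

Several ideas come from earlier work. Joint spectral measures of left and right actions are central to [Zh]. The use of spectral gap and automorphisms to locate subalgebras goes back to [IM]. The thickness estimate adapts a familiar expansion argument from coding theory and bootstrap percolation (cf. [SS], [BPP]). The end of Section 3 follows [Io, Corollary 1.2], and the path to the flip in Section 4 is Popa's malleable deformation ([Po3]). Our argument needs infinitely many tensor legs in the base, and we do not settle the analogue of Theorem 0.1 for the bases $\mathbb M_n(\mathbb C)$.

Section 1 collects conjugacy criteria for cores. Section 2 proves Theorem 0.3, in a form that also covers endomorphisms and amplifications. Section 3 embeds a corner of one core into the other. Section 4 removes the remaining finite index ambiguity, and Section 5 derives Theorem 0.1 and Corollary 0.2.

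## 1. Technical results.

All factors have separable predual. For a II₁ factor $M$, we write $\lambda(x)\eta=x\eta$ and $\rho(x)\eta=\eta x$ for the left and right actions on $L^2(M)$. The set $\mathrm{End}(M)$ of unital normal $*$-endomorphisms and the group $\mathrm{Aut}(M)$ carry the topology of pointwise $\|\cdot\|_2$-convergence.

We call a subfactor $A\subset M$ a *$G$-core* if $A'\cap M=\mathbb C1$ and there are unitaries $\{u_g\}_{g\in G}$ normalizing $A$ such that
$$u_e=1,\qquad u_gu_h\in Au_{gh},\qquad L^2(M)=\bigoplus_{g\in G}L^2(A)u_g .$$
The core of $N\wr G$ is a $G$-core for every II₁ factor $N$. If $A\subset M$ is a $G$-core, then so is $A^t\subset M^t$, which is well defined up to unitary conjugacy.

For subfactors $A,B\subset M$, we write $B\prec A$, and say that *a corner of $B$ embeds into $A$*, if $L^2(M)$ has a non-zero $A$-$B$ subbimodule of finite dimension over $A$. This relation is preserved by amplification, and so is the existence of a unitary conjugating $B$ into $A$. We use Popa's criterion in the following form.

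**Theorem 1.1 ([Po1, Section 2]).** *Let $\mathcal U\subset\mathcal U(B)$ be a group generating $B$. Suppose that there are $m_1,\dots,m_n\in M$ and $c>0$ with $\sum_i\|E_A(bm_i)\|_2^2\ge c$ for all $b\in\mathcal U$. Then $B\prec A$.*

In the next three lemmas, $A\subset M$ is a $G$-core and $B\subset M$ is a subfactor with $B'\cap M=\mathbb C1$. In particular, $L^2(M)$ is an irreducible $M$-$B$ bimodule.

**Lemma 1.2.** *Let $f\ne0$ be a projection commuting with $\lambda(A)$ and $\rho(B)$, such that $f\lambda(u_g)f=0$ for all $g\ne e$. Then there is $w\in\mathcal U(M)$ with $fL^2(M)=L^2(A)w$ and $wBw^*\subset A$.*

*Proof.* Put $\mathcal H=fL^2(M)$. The spaces $u_g\mathcal H$ are mutually orthogonal. Their sum is an $M$-$B$ subbimodule, hence all of $L^2(M)$. It follows that $L^2(M)\simeq L^2(M)\otimes_A\mathcal H$ as left $M$-modules, so $\dim_A\mathcal H=1$.

Let $V:L^2(A)\to\mathcal H$ be a unitary map of left $A$-modules. The right action of $B$ gives a homomorphism $\phi:B\to A$ with $V(\eta)b=V(\eta\phi(b))$. The unit vector $w=V(1)$ satisfies $wb=\phi(b)w$ for all $b\in B$. Hence $w^*w\in L^1(M)$ commutes with $B$, and so it equals $1$. ∎

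**Lemma 1.3.** *If $w\in\mathcal U(M)$ and $wAw^*\subset A$, then $w\in\mathcal U(A)u_g$ for some $g\in G$. Consequently, if $A$ can be unitarily conjugated into $B$, then every unitary $w$ with $wBw^*\subset A$ satisfies $wBw^*=A$.*

*Proof.* Write $w=\sum_ga_gu_g$ and $\phi=\mathrm{Ad}(w)|_A$. Then $\phi(a)a_gu_g=a_gu_ga$ for all $a\in A$, so $w^*a_gu_g\in A'\cap M=\mathbb C1$. Choosing $g$ with $a_g\ne0$ proves the first assertion.

If $vAv^*\subset B$ and $wBw^*\subset A$, the first assertion gives $A=wvA(wv)^*\subset wBw^*$. ∎

A bimodule between II₁ factors has *finite index* if it is finite dimensional on both sides. Such a bimodule is a finite direct sum of irreducible ones, and Frobenius reciprocity holds for finite index bimodules (see [Bi]).

**Lemma 1.4.** *If $A\prec B$ and $B\prec A$, then $L^2(M)$ contains an irreducible $A$-$B$ bimodule $\mathcal H$ of finite index. Moreover, $L^2(M)$ is a direct sum of irreducible $A$-$B$ bimodules, each isomorphic to some $u_g\mathcal H$.*

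*Proof.* Let $\mathcal K_1,\mathcal K_2\subset L^2(M)$ be non-zero $A$-$B$ subbimodules, finite dimensional over $A$ and over $B$, respectively. The translates $u_g\mathcal K_1$ span $L^2(M)$, so one of them is not orthogonal to $\mathcal K_2$. By polar decomposition, $\mathcal K_2$ has a non-zero subbimodule isomorphic to a subbimodule of that translate. This subbimodule has finite index, so it contains an irreducible $\mathcal H$. The last assertion holds because the translates $u_g\mathcal H$ span $L^2(M)$. ∎

## 2. Endomorphisms close to the identity.

*Definition 2.1.* A $G$-core $A\subset M$ is *locally rigid* if for every $\varepsilon>0$ there is a neighborhood of $\mathrm{id}$ in $\mathrm{End}(M)$ with the following property. For each $\psi$ in this neighborhood, the von Neumann algebra
$$\mathcal N_\psi=\lambda(A)\vee\rho(\psi(A))$$
has a central projection $f$ such that
$$\|f(1)-1\|_2\le\varepsilon\qquad\text{and}\qquad f\lambda(u_g)f=0\quad\text{for all }g\ne e.$$

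*Notation 2.2.* In the next two results, $N$ is a II₁ factor, $G$ is non-amenable, $M=N\wr G$ and $A$ is its core. For $D\subset G$, we put $A_D=\overline{\bigotimes}_DN$. We fix a self-adjoint unitary $z\in N$ of trace zero and denote by $z_i$ its copy at $i\in G$. Thus $u_gz_iu_g^*=z_{gi}$.

Let $\mathcal G\subset\mathcal U(M)$ be the group generated by the $u_g$ and the $z_i$. It has a homomorphism onto $G$ sending $u_g$ to $g$ and $z_i$ to $e$. Each $\psi\in\mathrm{End}(M)$ gives a unitary representation
$$\pi_\psi(s)\eta=s\,\eta\,\psi(s)^*,\qquad s\in\mathcal G,\ \eta\in L^2(M).$$
We denote by $e_{\mathbb C}$ the projection of $L^2(M)$ onto $\mathbb C1$. For a probability measure $\nu$ on $G$, we denote by $\|\nu\|$ its norm as a convolution operator on $\ell^2(G)$.

We first show that the spectral gap of $M$ survives twisting by $\psi$.

**Lemma 2.3.** *There is a finitely supported symmetric probability measure $\mu$ on $\mathcal G$ whose image $\nu$ on $G$ satisfies $\|\nu\|<1/2$, and such that*
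$$\|\pi_\psi(\mu)-e_{\mathbb C}\|\le1/16$$
*for all $\psi$ close enough to $\mathrm{id}$.*

*Proof.* Choose an orthonormal basis of $L^2(N)$ containing $1$. The corresponding elementary tensors other than $1$, multiplied by the $u_g$, form an orthonormal basis of $L^2(M)\ominus L^2(L(G))$. Conjugation by $G$ permutes this basis with finite stabilizers. The resulting representation is therefore contained in a multiple of the regular one.

Since $G$ is non-amenable, it has a finite symmetric subset $S_0$ for which multiples of the regular representation have no almost invariant vectors. Also, for $\eta\in L^2(L(G))$ we have $\|z_e\eta z_e-\eta\|_2=\sqrt2\,\|\eta-\tau(\eta)1\|_2$. Setting $S=\{u_g\}_{g\in S_0}\cup\{z_e\}$, we obtain $C>0$ such that
$$\|\eta-\tau(\eta)1\|_2\le C\max_{s\in S}\|s\eta s^*-\eta\|_2\qquad\text{for all }\eta\in L^2(M).\tag{2.1}$$

*Claim.* There is $\kappa\in(0,1)$ with the following property. If $\|\psi(s)-s\|_2\le\kappa$ and $\|\pi_\psi(s)\eta-\eta\|_2\le\kappa$ for all $s\in S$, where $\eta$ is a unit vector, then $\tau(\eta)\ne0$.

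Write $\eta=hv$, with $h=(\eta\eta^*)^{1/2}$ and $v\in\mathcal U(M)$. For $s\in S$ we have $\|sh^2s^*-h^2\|_1\le2\kappa$, so the Powers–Størmer inequality gives $\|shs^*-h\|_2\le\sqrt{2\kappa}$. As $h$ is a positive unit vector, (2.1) implies
$$\|\eta-v\|_2=\|h-1\|_2\le\kappa':=2C\sqrt{2\kappa}.$$
Since $v$ is unitary, it follows that $\|svs^*-v\|_2\le2\kappa+2\kappa'$. By (2.1) again, the distance from $\eta$ to $\mathbb C1$ is at most $\kappa'+C(2\kappa+2\kappa')$. This is less than $1$ for small $\kappa$, which proves the claim.

Let $\mu_0=\frac12\delta_1+\frac1{2|S|}\sum_{s\in S}\delta_s$ and $T_\psi=\pi_\psi(\mu_0)$. Then $0\le T_\psi\le1$ and
$$\sum_{s\in S}\|\pi_\psi(s)\eta-\eta\|_2^2=4|S|\,\langle(1-T_\psi)\eta,\eta\rangle .$$
Put $c=\kappa^2/(4|S|)$ and let $P_\psi$ be the spectral projection of $T_\psi$ for $[1-c,1]$. By the claim, for $\psi$ near $\mathrm{id}$ the range of $P_\psi$ contains no unit vector orthogonal to $1$. Hence $P_\psi$ has rank at most one.

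As $\psi\to\mathrm{id}$, we have $T_\psi(1)\to1$. Therefore $P_\psi$ and $T_\psi P_\psi$ both tend to $e_{\mathbb C}$ in norm, and for every $n$,
$$\limsup_{\psi\to\mathrm{id}}\|T_\psi^n-e_{\mathbb C}\|\le(1-c)^n .$$
The image of $\mu_0$ on $G$ has norm less than $1$, by the choice of $S_0$. So $\mu=\mu_0^{*n}$ works for large $n$. ∎

**Theorem 2.4.** *If $N$ is a II₁ factor and $G$ is non-amenable, then the core of $N\wr G$ is locally rigid.*

*Proof.* Let $\mu,\nu$ be as in Lemma 2.3 and let $F=F^{-1}$ be the support of $\nu$. For a finite set $P\subset G$,
$$|P|=\langle1_P*\nu,1_{PF}\rangle\le\tfrac12|P|^{1/2}|PF|^{1/2},$$
so $|PF|\ge4|P|$. Taking for $W$ a large power of $F$, we find $d>0$ such that
$$2^{d/2}>|F|\qquad\text{and}\qquad|PW|\ge d|P|\quad\text{for all finite }P\subset G.\tag{2.2}$$
None of these choices depends on $\psi$.

*Step 1. The thick part of a set.* For $J\subset G$, define
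$$K_0(J)=\{k\in G\mid kW\subset J\},\qquad K_{n+1}(J)=\{k\in K_0(J)\mid\nu(k^{-1}K_n(J))\ge3/4\}.$$
These sets decrease with $n$, increase with $J$, and satisfy $K_n(gJ)=gK_n(J)$. Let $K(J)=\bigcap_nK_n(J)$. Since $F$ is finite,
$$kW\subset J\quad\text{and}\quad\nu(k^{-1}K(J))\ge3/4\qquad\text{for all }k\in K(J).\tag{2.3}$$

Fix $\psi\in\mathrm{End}(M)$. The symmetries $\lambda(z_i)$ and $\rho(\psi(z_i))$, $i\in G$, all commute. Let $E$ be their joint spectral measure on the space of pairs $(x,x')\in\{\pm1\}^G\times\{\pm1\}^G$. Since $\lambda$ is normal, $E$ vanishes on $\{(x,x')\mid x\in\Omega_0\}$ whenever $\Omega_0$ is a Borel null set for the uniform product measure.

Write $J=J(x,x')=\{i\in G\mid x_i=x'_i\}$ and put
$$p_n=E(\{e\notin K_n(J)\}),\qquad y=E(\{e\in K(J)\})=1-\sup_np_n .$$
These projections belong to $\mathcal N_\psi$.

*Step 2. The projection $y$ almost fixes $1$.* If $s\in\mathcal G$ has image $g\in G$, then conjugation by $\pi_\psi(s)$ replaces $(x_i,x'_i)$ by $(x_{gi},x'_{gi})$. Thus
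$$\pi_\psi(s)p_n\pi_\psi(s)^*=E(\{g\notin K_n(J)\}).$$
The definition of $K_{n+1}$ now gives the following inequality between commuting positive operators:
$$p_{n+1}\le p_0+4\sum_s\mu(s)\,\pi_\psi(s)p_n\pi_\psi(s)^*.$$
Let $t_n=\|p_n(1)\|_2$, and let $\delta$ be the maximum of $\|\psi(s)-s\|_2$ over the support of $\mu$. Note that $\|\pi_\psi(s)^*(1)-1\|_2\le\delta$ on this support, and that $\|e_{\mathbb C}\,p_n(1)\|_2=t_n^2$. For $\psi$ near $\mathrm{id}$, Lemma 2.3 yields
$$t_{n+1}\le t_0+4\delta+4\|\pi_\psi(\mu)\,p_n(1)\|_2\le t_0+4\delta+4t_n^2+t_n/4 .$$
Moreover, $t_0\le\frac12\sum_{i\in W}\|\psi(z_i)-z_i\|_2$.

Let $0<\varepsilon\le1/16$. For $\psi$ close enough to $\mathrm{id}$ we have $t_0+4\delta\le\varepsilon/2$, and induction gives $t_n\le\varepsilon$ for all $n$. Hence $\|y(1)-1\|_2\le\varepsilon$.

*Step 3. Translates of $y$ are disjoint.* For a finite set $D\subset G$, let
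$$y_D=E(\{e\in K(J\cup D)\}).$$
Then $y\le y_D$. Since $y_D$ depends only on the coordinates outside $D$, it commutes with $\lambda(A_D)$ and $\rho(\psi(A_D))$. We claim that
$$y_D\,\lambda(u_g)\,y_D=0\qquad\text{for all }g\ne e.\tag{2.4}$$

Put $J'=\{i\mid x_{gi}=x'_i\}$, so that $\lambda(u_g)y_D\lambda(u_g)^*=E(\{e\in K(J'\cup D)\})$. Suppose that $(x,x')$ is such that $e$ belongs to $K=K(J\cup D)\cap K(J'\cup D)$. By (2.3),
$$KW\subset D\cup\{i\mid x_i=x_{gi}\}\qquad\text{and}\qquad\nu(k^{-1}K)\ge1/2\quad\text{for all }k\in K.$$
Consider the graph on $K$ joining $k$ to $kh$ for $h\in F$, and let $K'$ be the component of $e$. If $K'$ were finite, we would have $\langle1_{K'}*\nu,1_{K'}\rangle\ge|K'|/2$, contradicting $\|\nu\|<1/2$. So $K'$ is infinite, and $x$ has the following property:

$(*)$ For every $n$, there is a self-avoiding path $P$ with $n$ vertices, starting at $e$ and with steps in $F$, such that $x_i=x_{gi}$ for all $i\in PW\setminus D$.

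Now let $x$ be uniformly distributed. For a finite set $I\subset G$, the probability that $x_i=x_{gi}$ for all $i\in I$ is at most $2^{-|I|/2}$. Indeed, delete one point from each coset $\langle g\rangle i$ contained in $I$. At least half of $I$ remains, and the remaining pairs $\{i,gi\}$ are the distinct edges of a forest, so the corresponding events are independent.

By (2.2), the probability of $(*)$ is therefore at most
$$|F|^n\,2^{-(dn-|D|)/2}$$
for every $n$. Hence it is zero, and (2.4) follows.

*Step 4. Conclusion.* By (2.4), we have $y\,T\lambda(u_g)\,y=0$ for $g\ne e$ and $T\in\lambda(A_D)\rho(\psi(A_D))$. As $D$ is arbitrary, this holds for all $T\in\mathcal N_\psi$. Thus $y$ and $\lambda(u_g)y\lambda(u_g)^*$ have orthogonal central supports in $\mathcal N_\psi$. Since $\lambda(u_g)$ normalizes $\mathcal N_\psi$, the central support $f$ of $y$ satisfies Definition 2.1. ∎

**Lemma 2.5.** *If $A\subset M$ is locally rigid, then so is $A^t\subset M^t$, for every $t>0$.*

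*Proof.* Let $\tilde A\subset\tilde M$ be the tensor product of $A\subset M$ with $\mathbb B(\ell^2)$. Write $M=q\tilde Mq$ and $M^t=p\tilde Mp$, with $q=1\otimes e_{11}$ and $p\in\tilde A$.

Suppose that $\psi_n\to\mathrm{id}$ in $\mathrm{End}(M^t)$. Using matrix units of $\tilde A$ with corner $p$, extend $\psi_n$ to trace preserving unital endomorphisms $\tilde\psi_n$ of $\tilde M$. These converge to the identity in $\|\cdot\|_2$ on $\tilde M\cap L^2(\tilde M)$. Choose unitaries $w_n$ with $\|w_n-1\|_2\to0$ and $w_n\tilde\psi_n(q)w_n^*=q$. The restrictions $\psi'_n$ of $\mathrm{Ad}(w_n)\circ\tilde\psi_n$ to $M$ tend to $\mathrm{id}$.

Consider $\tilde{\mathcal N}_n=\lambda(\tilde A)\vee\rho(\tilde\psi_n(\tilde A))$ acting on $L^2(\tilde M)$. The projections $\lambda(p)\rho(p)$ and $\lambda(q)\rho(\tilde\psi_n(q))$ have central support $1$. The first corner is $\mathcal N_{\psi_n}$, and the map $\eta\mapsto\eta w_n^*$ identifies the second with $\mathcal N_{\psi'_n}$. This identifies the three centers, compatibly with the left action of $G$.

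Local rigidity of $A\subset M$ thus gives central projections $f_n\in\tilde{\mathcal N}_n$, orthogonal to their non-trivial $G$-translates, with $\|f_n(q)-q\|_2\to0$. Write $p$ as a finite sum $\sum_ia_iqa_i^*$ with $a_i\in\tilde Aq$. Since $f_n$ commutes with $\lambda(a_i)\rho(\tilde\psi_n(a_i^*))$, we get $\|f_n(p)-p\|_2\to0$, as required. ∎

**Corollary 2.6.** *Let $A\subset M$ be a locally rigid $G$-core and let $0<\varepsilon\le1/8$. There is a neighborhood $\mathcal V$ of $\mathrm{id}$ in $\mathrm{Aut}(M)$ such that the following hold.*

*(i) Every $\beta\in\mathcal V$ can be written as $\mathrm{Ad}(w)\circ\beta'$, with $\|w-1\|_2\le\varepsilon$ and $\beta'(A)=A$.*

*(ii) If $\beta$ is joined to $\mathrm{id}$ by a path in $\mathcal V$, then moreover $\beta'(Au_g)=Au_g$ for all $g\in G$.*

*Furthermore, every automorphism in the identity component of $\mathrm{Aut}(M)$ maps $A$ onto a unitary conjugate of $A$.*

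*Proof.* (i) Let $\beta$ be close to $\mathrm{id}$, so that $\beta^{-1}$ is too. Lemma 1.2 gives a unitary $v$ with $v\beta(A)v^*\subset A$ such that $1$ is within $\varepsilon/2$ of $L^2(A)v$. Applied to $\beta^{-1}$, it shows that $A$ can be conjugated into $\beta(A)$. By Lemma 1.3, $v\beta(A)v^*=A$.

Write $E_A(v^*)=a|E_A(v^*)|$ with $a\in\mathcal U(A)$. Then
$$\|v^*-a\|_2^2=2-2\tau(|E_A(v^*)|)\le2\|v^*-E_A(v^*)\|_2^2\le\varepsilon^2 .$$
So we can take $w=(av)^*$.

(ii) Let $(\beta_t)$ be the path and fix $g\in G$. By (i) and Lemma 1.3, $\beta_t(u_g)$ is within $2\varepsilon$ of $\mathcal U(A)u_{g_t}$ for some $g_t\in G$. Distinct cosets $\mathcal U(A)u_k$ are at distance $\sqrt2$. Hence $g_t$ is locally constant in $t$, and so it equals $g$.

Finally, by (i), the automorphisms mapping $A$ onto a unitary conjugate form an open subgroup of $\mathrm{Aut}(M)$. ∎

Theorem 2.4 and Corollary 2.6(i) prove Theorem 0.3.

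## 3. Embedding a corner of the core.

*Notation 3.1.* In this section and the next, $M=R\wr H$, with core $B$, Bernoulli shift $\sigma$ and canonical unitaries $\{v_h\}_{h\in H}$. We write $R=\overline{\bigotimes}_{l\ge1}\mathbb M_2(\mathbb C)$. The $l$-th leg at the site $h$ is generated by two anticommuting self-adjoint unitaries $X_{h,l}$ and $Z_{h,l}$.

Let $M_j\subset M$ be generated by the $v_h$ and the legs $l\le j$ at all sites. Since $\bigcup_jM_j$ is dense in $M$, each neighborhood of $\mathrm{id}$ contains all endomorphisms fixing $M_j$ pointwise, once $j$ is large.

An endomorphism of $R$ *induces* an endomorphism of $M$, which acts by the given one at every site and fixes the $v_h$.

**Theorem 3.2.** *If $A\subset M=R\wr H$ is a locally rigid $G$-core, then $B\prec A$.*

*Proof.* Call a set of unitaries of $M$ *$\delta$-bounded* if there is a finite $K\subset G$ such that each of its elements is within $\delta$, in $\|\cdot\|_2$, of a contraction in $\sum_{g\in K}Au_g$. By Kaplansky's theorem, a singleton is $\delta$-bounded for every $\delta>0$. The product of a $\delta$-bounded set and a $\delta'$-bounded set is $(\delta+\delta')$-bounded.

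Put $\varepsilon=1/40$ and take $\mathcal V$ as in Corollary 2.6. Fix $j$ such that $\mathcal V$ contains all automorphisms fixing $M_j$ pointwise. Let $\mathcal X$ and $\mathcal Z$ be the abelian groups generated by the $X_{h,l}$ and by the $Z_{h,l}$, respectively, where $h\in H$ and $l\ge j+2$.

*Claim.* The set $\mathcal X\cup\mathcal Z$ is $4\varepsilon$-bounded.

Put $x=X_{e,j+1}$. For $b\in\mathcal X\cup\mathcal Z$, consider the projection
$$p_b=\tfrac14(1-Z_{e,j+1})(1-b).$$
Its translates $\sigma_h(p_b)$ commute with each other, and each $X_{h,l}$ and $Z_{h,l}$ commutes with all but finitely many of them. Therefore
$$\beta_{b,t}=\prod_{h\in H}\mathrm{Ad}\big(\exp(i\pi t\,\sigma_h(p_b))\big),\qquad t\in\mathbb R,$$
is a well defined continuous one-parameter group of automorphisms of $B$. It commutes with $\sigma$, so it extends to $M$ by fixing the $v_h$. The extensions fix $M_j$ pointwise, hence they all lie in $\mathcal V$.

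The unitary $x$ commutes with $\sigma_h(p_b)$ for $h\ne e$. The symmetry
$$c=\exp(i\pi p_b)=\tfrac12(1+Z_{e,j+1})+\tfrac12(1-Z_{e,j+1})\,b$$
satisfies $xcx=cb$. Thus $\beta_{b,1}(x)=cxc=xb$, that is,
$$b=x\,\beta_{b,1}(x).$$

Choose a finite $K\subset G$ and a contraction $x_0\in\sum_{g\in K}Au_g$ with $\|x-x_0\|_2\le\varepsilon$. This choice does not depend on $b$. By Corollary 2.6, $\beta_{b,1}=\mathrm{Ad}(w_b)\circ\beta'_b$, where $\|w_b-1\|_2\le\varepsilon$ and $\beta'_b$ preserves every $Au_g$. Then $x_0\beta'_b(x_0)$ is a contraction in $\sum_{g\in K^2}Au_g$, and it is within $4\varepsilon$ of $b$. This proves the claim.

To treat the first $j+1$ legs, let $\gamma\in\mathrm{Aut}(M)$ be induced by the inner automorphism of $R$ which exchanges the legs $l$ and $l+j+1$ for all $l\le j+1$. It lies on a one-parameter group, so Corollary 2.6 gives $\gamma=\mathrm{Ad}(w)\circ\gamma'$ with $\gamma'(A)=A$. By Lemma 1.3, $\gamma'$ permutes the spaces $Au_g$. Approximating the single unitary $w$ within $\varepsilon$, we see that $\gamma(\mathcal X\cup\mathcal Z)$ is $6\varepsilon$-bounded.

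Let $\mathcal U$ be the group generated by all the $X_{h,l}$ and $Z_{h,l}$. It generates $B$, and
$$\mathcal U\subset\pm\,\mathcal X\,\mathcal Z\,\gamma(\mathcal X)\,\gamma(\mathcal Z).$$
So $\mathcal U$ is $20\varepsilon$-bounded, and $20\varepsilon=1/2$. Hence there is a finite $K'\subset G$ with
$$\sum_{g\in K'}\|E_A(bu_g^*)\|_2^2\ge3/4\qquad\text{for all }b\in\mathcal U,$$
and Theorem 1.1 applies. ∎

## 4. From finite index to unitary conjugacy.

When the groups have finite normal subgroups, mutual embedding of corners does not by itself imply conjugacy. To close this gap, we apply local rigidity to an endomorphism which is not onto.

**Theorem 4.1.** *Let $A\subset M=R\wr H$ be a locally rigid $G$-core such that $A\prec B$. Then $wBw^*\subset A$ for some $w\in\mathcal U(M)$.*

*Proof.* By Theorem 3.2 and Lemma 1.4, there is an irreducible finite index $A$-$B$ bimodule $\mathcal H\subset L^2(M)$. Every irreducible $A$-$B$ subbimodule $\mathcal K\subset L^2(M)$ is isomorphic to some $u_g\mathcal H$, that is, to $\mathcal H$ with its left action twisted by an automorphism. Therefore
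$$\overline{\mathcal K}\otimes_A\mathcal K\simeq\mathcal E:=\overline{\mathcal H}\otimes_A\mathcal H\tag{4.1}$$
for all such $\mathcal K$.

We will find $\mathcal K$ with $u_g\mathcal K\not\simeq\mathcal K$ for all $g\ne e$. The projection onto the span of all copies of $\mathcal K$ in $L^2(M)$ then satisfies the hypothesis of Lemma 1.2, and the theorem follows.

Fix $j$ such that Definition 2.1, with $\varepsilon=1/2$, applies to every endomorphism fixing $M_j$ pointwise. Split the positive integers into two infinite sets $I_1\supset\{1,\dots,j\}$ and $I_2$. This gives $B=B_1\overline\otimes B_2$, where $B_i$ is generated by the legs in $I_i$ at all sites. The increasing bijection from the positive integers onto $I_1$ induces $\psi\in\mathrm{End}(M)$, which fixes $M_j$ pointwise and satisfies $\psi(B)=B_1$. Let $f\ne0$ be the corresponding central projection of $\mathcal N_\psi$.

*Step 1. An irreducible subbimodule $\mathcal F\subset\mathcal E$ with a non-zero $B_2$-central vector is isomorphic to $L^2(B)$.*

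Pair the legs in $I_1$ with those in $I_2$. On each pair, the flip is inner, so it is the time one map of a one-parameter group. The tensor product of these groups induces a continuous one-parameter group $(\gamma_t)$ in $\mathrm{Aut}(M)$. It preserves $B$, and $\gamma_1$ exchanges $B_1$ and $B_2$.

By Corollary 2.6, $\gamma_t(A)=w_tAw_t^*$ for some unitary $w_t$. Then $w_t^*\gamma_t(\mathcal H)$ is an irreducible $A$-$B$ subbimodule of $L^2(M)$. Applying (4.1) to it shows that $\mathcal E$ is unchanged, up to isomorphism, when both actions of $B$ are twisted by $\gamma_t$.

Thus $\mathbb R$ acts on the finite set of isomorphism classes of irreducible subbimodules of $\mathcal E$. Since $\mathbb R$ is divisible, this action is trivial. Taking $t=1$, we conclude that $\mathcal F$ also has a non-zero $B_1$-central vector.

Let $\mathcal F_0\subset\mathcal F$ be the $B_1$-bimodule of $B_2$-central vectors. By uniqueness of the trace on $B_2$, the map $\eta\otimes b\mapsto\eta b$ is a $B$-bimodular isometry from $\mathcal F_0\otimes L^2(B_2)$ into $\mathcal F$. It is onto, by irreducibility. So $\mathcal F$ is a multiple of $\mathcal F_0$ as a $B_1$-bimodule, and $\mathcal F_0$ must contain a non-zero $B_1$-central vector. This vector is $B$-central, hence $\mathcal F\simeq L^2(B)$.

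*Step 2. For every irreducible $\mathcal K\subset L^2(M)$, the two actions of $A$ on*
$$\mathcal Y(\mathcal K)=\mathcal K_\psi\otimes_B\overline{\mathcal H}$$
*generate a factor.* Here the subscript $\psi$ means that the right action is composed with $\psi$.

View $\mathcal L=\overline{\mathcal H}\otimes L^2(B_2)$ as a $B$-$(A\overline\otimes B_2)$ bimodule, with $B_1$ acting on $\overline{\mathcal H}$ through $\psi^{-1}$. It is irreducible and of finite index. The $A$-$A$ bimodule $\mathcal Y(\mathcal K)$ is the restriction of $\mathcal K\otimes_B\mathcal L$. Frobenius reciprocity and (4.1) give
$$\dim\mathrm{End}(\mathcal K\otimes_B\mathcal L)=\dim\mathrm{Hom}\big(\mathcal E,\ \mathcal L\otimes_{A\overline\otimes B_2}\overline{\mathcal L}\big).$$

As a $B_2$-bimodule, $\mathcal L\otimes_{A\overline\otimes B_2}\overline{\mathcal L}$ is a multiple of $L^2(B_2)$. So each of its non-zero subbimodules has a non-zero $B_2$-central vector. By Step 1, the only irreducible bimodule it shares with $\mathcal E$ is $L^2(B)$. This one occurs exactly once in each, because $\mathcal H$ and $\mathcal L$ are irreducible.

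Hence $\mathcal K\otimes_B\mathcal L$ is irreducible. A central element of the algebra generated by the two actions of $A$ also commutes with the right action of $B_2$, so it is a scalar.

*Step 3. The $A$-$A$ bimodule $L^2(M)_\psi$ embeds into a direct sum of bimodules $\mathcal Y(\mathcal K)$.*

Let $m_1,\dots,m_r$ be an orthonormal basis of the right $B$-module $\mathcal H$, with supports $q_i=E_B(m_i^*m_i)$. Let $p_{\mathcal H}\in A'\cap\langle M,e_B\rangle$ be the projection onto $\mathcal H$. For $x\in M$, we have
$$\tau\Big(x\sum_im_im_i^*\Big)=\mathrm{Tr}(xp_{\mathcal H}).$$
So $\sum_im_im_i^*\in L^1(M)$ commutes with $A$, and it is therefore a scalar $c>0$. In particular, $m_i\in M$.

Identify $\overline{\mathcal H}$ with $\mathcal H^*\subset L^2(M)$ and define an $A$-$A$ bimodular map
$$\Phi:L^2(M)_\psi\otimes_B\overline{\mathcal H}\to L^2(M)_\psi,\qquad\Phi(\eta\otimes m^*)=\eta\,\psi(m^*)\quad(m\in\mathcal H\cap M).$$
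Every vector in the domain has the form $\sum_i\eta_i\otimes m_i^*$ with $\eta_i=\eta_i\psi(q_i)$, and its squared norm is $\sum_i\|\eta_i\|_2^2$. Thus $\Phi$ is bounded. It is onto, since it sends $\sum_i\eta\psi(m_i)\otimes m_i^*$ to $c\eta$. By Lemma 1.4, its domain is a direct sum of bimodules $\mathcal Y(\mathcal K)$, and polar decomposition gives the embedding.

*Step 4. Conclusion.* By Step 3, some non-zero subbimodule $\mathcal W\subset fL^2(M)_\psi$ embeds into some $\mathcal Y(\mathcal K)$.

Suppose that $u_g\mathcal K\simeq\mathcal K$. Then $u_g\mathcal W$ embeds into $\mathcal Y(u_g\mathcal K)\simeq\mathcal Y(\mathcal K)$. By Step 2, there is a non-zero $A$-$A$ bimodular map from $\mathcal W$ to $u_g\mathcal W$. Hence the central projections $f$ and $\lambda(u_g)f\lambda(u_g)^*$ of $\mathcal N_\psi$ are not orthogonal, which forces $g=e$. ∎

## 5. Applications.

*Proof of Theorem 0.1.* The factor $R\wr G$ contains $L(G)$, so it is not amenable. Therefore $H$ is not amenable either.

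Let $M=R\wr H$, with core $B$. Amplifying $\theta$ by $1/t$, we obtain a $G$-core $A\subset M$ such that $A^t\subset M^t$ is the image under $\theta$ of the core of $R\wr G$. By Theorem 2.4 and Lemma 2.5, both $A\subset M$ and $B^t\subset M^t$ are locally rigid.

Theorem 3.2, applied to $M=R\wr H$, gives $B\prec A$. Applied to $M^t\simeq R\wr G$, it gives $A^t\prec B^t$. Since $\prec$ is preserved by amplification, Theorem 4.1 applies to both wreath product decompositions. It shows that each of $A^t$ and $B^t$ can be unitarily conjugated into the other. By Lemma 1.3, $A^t=uB^tu^*$ for some unitary $u$.

By Lemma 1.3 again, the normalizer of a $G$-core modulo its unitary group is $G$. Hence $\theta'=\mathrm{Ad}(u^*)\circ\theta$ induces an isomorphism $\delta:G\to H$.

If $t=1$, then $\theta'(u_g)=w_gv_{\delta(g)}$ with $w_g\in\mathcal U(B)$. It follows that $w_{gh}=w_g\sigma_{\delta(g)}(w_h)$, and that $\theta'$ conjugates the Bernoulli shift of $G$ to $g\mapsto\mathrm{Ad}(w_g)\circ\sigma_{\delta(g)}$. ∎

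*Proof of Corollary 0.2.* By [Co], $L(K)\simeq L(K')\simeq R$. Thus $L(K\wr G)\simeq R\wr G$ and $L(K'\wr H)\simeq R\wr H$. These factors are isomorphic if $G\simeq H$, and both are isomorphic to $R$ if $G$ and $H$ are amenable. Conversely, if they are isomorphic and one of the groups is non-amenable, then $G\simeq H$ by Theorem 0.1. ∎
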